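\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{surfthm}{Theorem \ref{thm:surface}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Out}{\operatorname{Out}}

\title[Minimal stretch factors in $\Out(F_n)$]{The minimal stretch factor of a fully irreducible free group automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{free group, fully irreducible automorphism, stretch factor, train track, fibered cone}

\begin{document}

\begin{abstract}
We determine, for every $n\geq 2$, the least stretch factor $\delta_n$ of a fully irreducible element of $\Out(F_n)$. Apart from three exceptional ranks $n=4,7,8$, it is the largest root of $x^{n+2}-x-1$ if $3$ divides $n$, of $x^{n+2}-x^2-1$ if $n\equiv 5 \pmod 6$, and of $x^n-x-1$ otherwise. As a corollary, $n\log\delta_n$ converges to $\log 2$, which answers the free group version of a question of McMullen. The proof shows that an automorphism of small stretch factor is the shift of a periodic presentation with one relator of length at most eight.
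\end{abstract}

\maketitle

\section{Introduction}

An outer automorphism $\varphi$ of the free group $F_n$ is \emph{fully irreducible} if no positive power of it preserves the conjugacy class of a nontrivial proper free factor. Its \emph{stretch factor} is
$$\lambda(\varphi)=\sup_{g\in F_n}\ \limsup_{k\to\infty}\|\varphi^k(g)\|^{1/k},$$
where $\|\cdot\|$ is cyclically reduced word length. Bestvina--Handel \cite{BH} proved that $\lambda(\varphi)$ is the Perron--Frobenius eigenvalue of a non-negative integer matrix of size at most $3n-3$. Hence the fully irreducible elements of $\Out(F_n)$ have a least stretch factor $\delta_n>1$. The minimal stretch factor problem asks for its value.

The same problem for pseudo-Anosov maps has a long history. Penner \cite{Penner} showed that the logarithm of the minimum in genus $g$ has order $1/g$, and McMullen \cite{McM00} asked whether $g$ times this logarithm converges. Hironaka--Tsang \cite{HT} found an asymptotically sharp lower bound for fully punctured maps with at least two puncture orbits. Tsang--Zeng \cite{TZ} solved the problem for all but six punctured spheres.

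For free groups, the size of the matrix and an easy example give
$$\frac{\log 2}{3n-3}\leq \log\delta_n\leq\frac{\log 2}{n-1}.$$
Algom-Kfir--Rafi \cite{AR} proved a finiteness theorem for the mapping tori of automorphisms in this range, and analogues of the fibered cone and the Teichm\"uller polynomial were developed in \cite{AHR,DKL}. The number $\delta_2$ is the golden ratio. The closest work to ours is that of Hillen \cite{Hillen}, who bounded the stretch factor in terms of the number of folds, classified the train track maps with a single fold, and determined $\delta_3$ (see also \cite{AHLP}). To our knowledge, no value of $\delta_n$ with $n\geq4$ was known, nor whether $n\log\delta_n$ converges.

In this paper we solve the problem in every rank. More precisely, let $\theta_n$ be the positive root of the following polynomial:
$$
\begin{cases}
x^{n+2}-x-1 & \text{if } n\equiv 0 \pmod 3,\\
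x^{n+2}-x^2-1 & \text{if } n\equiv 5 \pmod 6,\\
x^{7}-x^2-x-1 & \text{if } n=4,\\
x^{15}-x^8-x^3-1 & \text{if } n=7,\\
x^{16}-x^5-x-1 & \text{if } n=8,\\
x^n-x-1 & \text{otherwise.}
\end{cases}
$$

\begin{mainthm}
For every $n\geq2$, the least stretch factor of a fully irreducible element of $\Out(F_n)$ is $\theta_n$.
\end{mainthm}

The first values, rounded, are as follows.
$$
\begin{array}{c|cccccccc}
n&3&4&5&6&7&8&9&10\\ \hline
\theta_n&1.1673&1.2032&1.1237&1.0970&1.1074&1.0828&1.0683&1.0758
\end{array}
$$
Some irreducibility hypothesis is needed. Cyclically permuting $m$ copies of the rank three minimizer gives an element of $\Out(F_{3m})$ with stretch factor $\theta_3^{1/m}$, and $\theta_3^3<1.6$.

The following can be read off from the polynomials.

\begin{cor}
We have $\lim_{n\to\infty} n\log\delta_n=\log 2$. The sequence $\delta_n$ is not monotone: $\delta_{n+1}>\delta_n$ whenever $3$ divides $n$.
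\end{cor}

Our method has a parallel in an idea of Baik--Shin--Wu \cite{BSW}. They treat all the monodromies in a fibered cone at once, by viewing each fiber as the quotient of one periodic object by a lattice. The Newton polytope controls how the lifted map spreads, and their estimate becomes a question about lattices. In our setting no cone is given in advance. We show that any automorphism which could beat $\theta_n$ is the shift of a periodic graph modulo one short relator. Its rank is read from the width of a Newton polytope, and the condition that the relator closes up confines the exponents to a lattice. It remains to minimize over these lattices.

As an application we obtain a lower bound for surfaces. Let $\delta_{g,1}$ be the least stretch factor of a pseudo-Anosov map of the once-punctured surface of genus $g$.

\begin{surfthm}
We have $\delta_{g,1}\geq\theta_{2g}$. In particular, $\liminf_{g\to\infty}\delta_{g,1}^{\,g}\geq\sqrt2$.
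\end{surfthm}

\subsection*{Outline}
Section 2 recalls train track maps and two results on directed graphs. In Section 3 we describe periodic presentations and use them to construct the minimizers. In Section 4 we show that every automorphism of small stretch factor has such a presentation. The main point is that the longest terms of the relator never cancel, so that its width computes the rank. The main theorem is proved in Section 5, and Section 6 contains applications.

\section{Notation and background}

Throughout, $r=n-1$, and $\bar e$ or $e^{-1}$ denotes the reverse of an oriented edge $e$.

Let $\varphi\in\Out(F_n)$ be fully irreducible and put $\lambda=\lambda(\varphi)$. Let $f:G\to G$ be a homotopy equivalence of a finite graph which represents $\varphi$, sends vertices to vertices, and sends edges to edge paths. The entry $A(e,e')$ of its \emph{transition matrix} counts the occurrences of $e'$ and $\bar e'$ in $f(e)$. The spectral radius of $A$ is at least $\lambda$. By tightening and collapsing forests one can make $A$ irreducible, without increasing the spectral radius or the number of edges. We call $f$ a \emph{train track map} if all the paths $f^k(e)$ are reduced.

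\begin{prop}[{\cite[Theorem 1.7]{BH}; see also \cite{Kapovich}}]\label{prop:BH}
There is a representative of $\varphi$ with irreducible transition matrix of spectral radius $\lambda$. Every such representative is a train track map, and its transition matrix is primitive.
\end{prop}

Among these representatives we fix one with the fewest edges. It induces a map $Df$ on the directions at the vertices. Two directions at a vertex lie in the same \emph{gate} if some power of $Df$ identifies them. A path $f^k(e)$ always enters and leaves a vertex through different gates, so every vertex has at least two gates. At a periodic vertex, each gate contains exactly one $Df$-periodic direction, and the number of gates is constant along the orbit. Let $W$ be the set of periodic vertices, and let $V=|W|$.

\begin{lem}\label{lem:gates}
The graph $G$ has at most $3r$ edges, and $V\leq 2r$. An orbit of $z$ periodic vertices carries at least $2z$ periodic directions. It carries exactly $3z$ if $z+V>2r$.
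\end{lem}

\begin{proof}
We claim that no vertex has exactly two gates with one of them a single direction $c$. The argument is a variant of the valence two homotopy of \cite{BH}.

Suppose otherwise, and let $D$ be the other gate. Let $\mu(e)>0$ be the limiting frequency of the edge $e$ in the iterates of an edge. Then $\mu A=\lambda\mu$ and $\mu(c)=\sum_{d\in D}\mu(d)$. Since $G$ is not a circle, the second equation shows that $c$ is not a loop. Let $p:G\to G/c$ be the collapse, and let $\iota$ be the homotopy inverse which extends each end in $D$ along $c$. The two equations show that the restriction of $\mu$ is a positive eigenvector, with eigenvalue $\lambda$, of the transition matrix of $pf\iota$. This contradicts the minimality of $G$, and proves the claim.

Thus all valences are at least three, and trivalent vertices have three gates. The identity $\sum_v(\operatorname{val}(v)-2)=2r$ gives the first two bounds. If an orbit of size $z$ contains no trivalent vertex, it also gives $2z+(V-z)\leq 2r$.
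\end{proof}

Let $\Gamma$ be the directed graph with adjacency matrix $A$, so that the vertices of $\Gamma$ are the edges of $G$. A \emph{cycle} means a simple directed cycle. We use the same letter for a cycle and for its length. Expanding the determinant gives
$$\det(I-XA)=\sum(-1)^m X^{c_1+\dots+c_m},$$
where the sum is over all sets $\{c_1,\dots,c_m\}$ of pairwise disjoint cycles. McMullen classified the possible intersection patterns when the growth rate is small.

\begin{prop}[{\cite[Theorem 1.6]{McM15}}]\label{prop:McM}
Suppose that a strongly connected directed graph has $E$ vertices and spectral radius $\lambda$, with $1<\lambda^E<8$. Then one of the following holds.
\begin{enumerate}
\item[(I)] There are at most seven cycles, and any two of them meet.
\item[(II)] The cycles are $x,y_1,\dots,y_k,w_1,\dots,w_l$, the disjoint pairs are exactly the pairs $\{x,y_j\}$, and
$$(k,l)\in\{(1,1),(1,2),(1,3),(2,1),(3,1)\}.$$
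\end{enumerate}
\end{prop}

In the notation of \cite{McM15}, the five patterns in (II) are $A_2^*$, $A_2^{**}$, $A_2^{***}$, $A_3^*$ and $Y^*$.

A \emph{minor} of a directed graph is obtained from a subgraph by repeatedly contracting an arrow which is the only one leaving its tail or the only one entering its head. Distinct cycles of a minor lift to distinct cycles, and disjoint cycles lift to disjoint cycles. We need a special case of a theorem of Guenin--Thomas.

\begin{prop}[\cite{GT}]\label{prop:GT}
Suppose that any two cycles of a directed graph meet, but no vertex lies on all of them. Then the graph has one of the following as a minor: an odd polygon with each side replaced by two opposite arrows, or a certain strongly connected graph with $7$ vertices and $14$ arrows.
\end{prop}

The last graph has at least $14-7+1=8$ cycles, and a doubled polygon with five or more sides has disjoint cycles. So if there are at most seven cycles, the minor is the doubled triangle. It has five cycles, three of which are digons with no common vertex.

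\section{Description of the periodic presentations and their monodromies}\label{sec:periodic}

Let $\widehat G$ be a connected graph with a finite vertex set $W$, of size $V$, and with oriented edges $e_i$, $i\in\Z$. Suppose that the shift $e_i\mapsto e_{i+1}$ is an automorphism of $\widehat G$. There are two possibilities.

\smallskip
\emph{Polygon type.} Here $W=\Z/z$, and $e_i$ runs from $i$ to $i+s$, where $s$ is prime to $z$. Edge paths project to walks on a $z$-gon whose sides are the residue classes of the subscripts. In a closed path, the signed number of letters is the same in each residue class. We call it the \emph{winding number}.

\smallskip
\emph{Bipartite type.} Here $W=\Z/z_1\sqcup\Z/z_2$ with $z_1,z_2$ coprime, and $e_i$ joins the two residues of $i$. Closed paths have even length, and the signs of their letters alternate.

\smallskip
Given a closed edge path $R$, let $\pi(R)$ be the quotient of the fundamental groupoid $\pi_1(\widehat G,W)$ by all the shifts of $R$. We call this a \emph{periodic presentation}. The next lemma is a groupoid form of a classical fact about one-relator groups (compare \cite{Brown}).

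\begin{lem}\label{lem:width}
Let $R$ be cyclically reduced, with least subscript $0$ and greatest subscript $K>0$. Suppose that $0$ occurs exactly once. Then $\pi(R)$ is finitely generated if and only if $K$ occurs exactly once. In that case it is the fundamental groupoid of the graph with edges $e_1,\dots,e_K$, which has rank $K-V+1$.
\end{lem}

\begin{proof}
Let $G_i$ be the graph on $W$ with edges $e_{i+1},\dots,e_{i+K}$. A shift of $R$ expresses $e_i$ as a reduced path $\omega$ in $G_i$. This defines a morphism $\pi_1(G_{i-1},W)\to\pi_1(G_i,W)$, and $\pi(R)$ is the direct limit of these.

Regard paths as words in a free group. Write $\omega=a\omega'a'$, where $a$ and $a'$ lie in $H=\langle e_{i+1},\dots,e_{i+K-1}\rangle$, and $\omega'$ begins and ends with $e_{i+K}^{\pm1}$. Every nonzero power of $\omega'$ also begins and ends with $e_{i+K}^{\pm1}$. So $H$ and $\omega$ generate a free product, and the morphism is injective.

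If $\omega'$ is a single letter, the morphism is an isomorphism. Otherwise every element of $\langle H,\omega\rangle$ outside $H$ contains $e_{i+K}^{\pm1}$ at least twice. The limit is then a strictly increasing union, so it is not finitely generated.
\end{proof}

We usually write the relator as a relation
\begin{equation}\label{eq:rel}
e_0=e_{c_1}^{\epsilon_1}\cdots e_{c_N}^{\epsilon_N},\qquad c_j>0,\quad \epsilon_j=\pm1 .
\end{equation}
If $K$ occurs once, then $e_i\mapsto e_{i-1}$ defines a homotopy equivalence of the graph with edges $e_1,\dots,e_K$. We call it the \emph{monodromy}. The spectral radius of its transition matrix is the positive solution of $\sum_j x^{-c_j}=1$.

This is the counterpart of the description of fibers in \cite[Section 3]{BSW}. Regard the $c_j$ as the values of a primitive class $\alpha$ on the basis of $\Z^N$. Then \eqref{eq:rel} is the quotient by $\alpha^\perp$ of a single $\Z^N$-periodic relation, and the monodromy is a deck transformation. The number $K$ is the $\alpha$-width of the Newton polytope of $1-X_1-\dots-X_N$.

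\begin{prop}\label{prop:upper}
For every $n\geq2$ we have $\delta_n\leq\theta_n$.
\end{prop}

\begin{proof}
Consider the following presentations. In the second row $a=n+2$, and $b=n+1$ if $3\mid n$, while $b=n$ if $n\equiv5\pmod 6$. In the last two rows $e_i$ runs from $\Z/5$ to $\Z/4$.
$$
\begin{array}{c|l|l|l}
\text{rank}&\text{vertices}&\text{relation}&P(X)\\ \hline
n&z=1&e_0=e_ne_{n-1}&1-X^{n-1}-X^n\\
n&z=3,\ s=b&e_0=\bar e_a\bar e_b&(1+X^a+X^b)/(1+X+X^2)\\
4&z=4,\ s=1&e_0=\bar e_7\bar e_6\bar e_5&1-X+X^4\\
7&\Z/5\sqcup\Z/4&e_0=e_{15}\bar e_7e_{12}&1-X+X^4-X^6+X^7\\
8&\Z/5\sqcup\Z/4&e_0=e_{15}\bar e_{11}e_{16}&1-X+X^4-X^6+X^8
\end{array}
$$
The first two rows are maps with a single fold, as in \cite{Hillen}. For each $n$, one of these monodromies $\varphi$ has rank $n$ and a transition matrix of spectral radius $\theta_n$. It remains to see that it is fully irreducible.

The last column is $\det(I-X\varphi_*)$ on first homology. By the cellular chain complex it equals $(1-X)(1-\sum\epsilon_jX^{c_j})/\prod(1-X^z)$, where $z$ runs over the sizes of the vertex orbits. It suffices to show that $P$ is irreducible and that no ratio of two distinct roots is a root of unity. Indeed, every power of $\varphi_*$ is then irreducible over $\Q$.

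In the first two rows $P$ is irreducible by the theorems of Selmer \cite{Selmer} and Ljunggren \cite{Ljunggren}, and it is not cyclotomic. The case $n=2$ is clear, so let $n\geq3$. Suppose that $\xi$ and $\zeta\xi$ are roots, where $\zeta\neq1$ is a root of unity. Let $a,b$ be the two exponents of the trinomial, which are coprime. We have two linear equations for $\xi^a$ and $\xi^b$. If $\zeta^a=\zeta^b$, they force $\zeta^a=\zeta^b=1$, which is impossible. So the equations are independent, and $\xi\in\Q(\zeta)$.

By Schinzel's theorem \cite{Schinzel}, a nonzero algebraic integer of degree $n$ in a cyclotomic field is a root of unity or has Mahler measure at least $((1+\sqrt5)/2)^{n/2}$. This exceeds $2$, whereas our trinomials have Mahler measure at most $\sqrt3$. This is a contradiction.

In the other rows we show that the Galois group of $P$ is primitive.
\begin{itemize}
\item For $n=4$, the polynomial is irreducible modulo $2$, and has irreducible factors of degrees $1$ and $3$ modulo $3$.
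\item For $n=7$, it is irreducible modulo $2$ and has prime degree.
\item For $n=8$, its irreducible factors modulo $2$ are $X^3+X^2+1$ and $X^5+X^4+X^2+X+1$. It has no real root, because $P(X)\geq1-X+\frac34X^4>0$. So it is irreducible, and its Galois group contains a $5$-cycle.
\end{itemize}
If one ratio of distinct roots were a root of unity, then by primitivity all of them would be. All the roots would then have modulus one. This is impossible, because $P$ is not reciprocal.
\end{proof}

\section{The relationship between small stretch factors and periodic presentations}\label{sec:structure}

In this section and the next, $n\geq3$ and $\varphi$ is fully irreducible with $\lambda<\theta_n$. We keep the notation of Section 2 and put $t=1/\lambda$, so that $\det(I-tA)=0$.

The number $\theta_n$ is at most the positive root of $x^n-x-1$. For $n=4,7,8$ these roots exceed $1.22$, $1.11$ and $1.09$, and the other cases are clear. Therefore
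\begin{equation}\label{eq:basic}
t^r(1+t)>1,\qquad\text{and in particular}\qquad t^r>\tfrac12 .
\end{equation}
By convexity it follows that
\begin{equation}\label{eq:pair}
t^a+t^b>1\quad\text{for all integers $a,b$ with } a+b\leq 2r+1 .
\end{equation}
Since $\lambda^{3r}<8$, Proposition \ref{prop:McM} applies to $\Gamma$.

The map $f$ induces an automorphism of the groupoid $\pi=\pi_1(G,W)$. For an edge $e$ and $i\in\Z$, define $e_i=f_*^{-m}[f^{m-i}(e)]$ for large $m$. Now $\pi$ is the direct limit under $f$ of the edge path groupoid of $G$. So it has a presentation whose generators are all the $e_i$, and whose relations say that $e_i$ is the word $f(e)$ with all subscripts equal to $i+1$.

Suppose that a set of edges of $G$ meets every cycle of $\Gamma$. Then all other generators can be eliminated. Up to shifts, one relation remains for each edge $e$ in the set. The letters on its right side correspond to the first return paths in $\Gamma$ from $e$ to the set, and their subscripts are the lengths of these paths.

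Such a relation is \emph{legal}: replacing each letter $e_i$ by $f^{m-i}(e)$, for large $m$, turns it into an equality of reduced paths. In particular its right side is a reduced word.

\begin{prop}\label{prop:structure}
The groupoid $\pi$ is presented by the shifts of one of the following systems of legal relations.
\begin{enumerate}
\item[(A)] A single relation \eqref{eq:rel} with $2\leq N\leq7$. Here
$$\det(I-XA)=1-\sum_j X^{c_j}.$$
\item[(B)] Two relations $e_0=e'_0e_x^{\epsilon}$ and $e'_0=\Omega$. The letters of $\Omega$ are, in some order, $(e'_{y_j})^{\pm1}$ for $j\leq k$ and $e_{w_i}^{\pm1}$ for $i\leq l$, where $(k,l)$ is as in Proposition \ref{prop:McM}. Here
$$\det(I-XA)=(1-X^x)\Bigl(1-\sum_j X^{y_j}\Bigr)-\sum_i X^{w_i}.$$
\end{enumerate}
Moreover $\pi=\pi(R)$ for a closed path $R$. Its list of subscripts is $0,c_1,\dots,c_N$ in case (A). In case (B) the list consists of $0$, $x$, the $y_j$, the $x+y_j$ and the $w_i$, and if $l\geq2$ then $R$ is a path in the edges $e_i$. In both cases the greatest subscript $K$ occurs exactly once in the list, and
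$$K=r+V\leq3r .$$
\end{prop}

\begin{proof}
We proceed in three steps.

\smallskip
Step 1. \emph{Choose the generators.} Suppose that $\Gamma$ is of type (I), so that $\sum t^c=1$, where $c$ runs over the cycles. If no vertex lies on all the cycles, then Proposition \ref{prop:GT} gives a doubled triangle as a minor. The lifts of its three digons pass through each vertex at most twice in total, so their lengths add up to at most $6r$. Then $\sum t^c\geq3t^{2r}+2t^{3r}>1$, a contradiction. So there is a common vertex $e$, and we obtain (A).

Suppose that $\Gamma$ is of type (II) with $k=1$, and write $y=y_1$. A path which leaves $x$ must reach $y$ before returning to $x$, since otherwise a second cycle would be disjoint from $y$. The same holds with $x$ and $y$ exchanged. So a connecting path from $x$ to $y$ and one from $y$ to $x$ have disjoint interiors, and each such pair determines a different cycle $w_i$. Since $l\leq3$, the connecting path in one direction is unique, say that from $x$ to $y$. Let $e$ and $e'$ be its endpoints.

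Suppose that $\Gamma$ is of type (II) with $k\geq2$, so that $l=1$. Delete an arrow of $x$ which is not on $w_1$. At most four cycles remain, and any two of them meet. By Proposition \ref{prop:GT} they have a common vertex $e'$. Choose $e$ on both $x$ and $w_1$. First return paths from $e$ to $e'$ and from $e'$ to $e$ concatenate to a simple cycle, since otherwise $x$ would meet some $y_j$. So each of these paths is unique.

In both situations there are exactly two first return paths from $e$, namely $x$ and one path to $e'$. After reorienting $e$ and $e'$ and shifting the subscripts of $e'$, we obtain (B).

\smallskip
Step 2. \emph{Simplify the second relation.} If $\Omega$ contains a subword $(e'_ye_{x+y}^\epsilon)^{\pm1}$, replace it by $e_y^{\pm1}$. This preserves legality, the groupoid and the displayed polynomial, and it lowers $k$ by one. If $k$ reaches zero, we eliminate $e'$ and obtain (A). So in case (B) we may assume that there is no such subword.

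\smallskip
Step 3. \emph{Compute the width.} In case (A) the relator is cyclically reduced, and Lemma \ref{lem:width} gives the last assertion. In case (B), we will produce a relator $R$ with the stated subscripts, in which all the letters of subscript $K$ lie in one reduced subword that omits the letter of subscript $0$. That letter cannot cancel, so all the letters of subscript $K$ survive cyclic reduction. Lemma \ref{lem:width} then applies again.

If $k=1$, substitute $e'_i=e_ie_{x+i}^{-\epsilon}$ in the second relation. The word $\Omega$ remains reduced. Indeed, a cancellation of the letter $e_{x+y}$ is excluded by Step 2. A cancellation of the letter $e_y$ would need a subword $(\bar e_ye'_y)^{\pm1}$ of $\Omega$. This contradicts legality, because $e_y$ begins with $e'_y$. Since $K\geq x+y$, all the letters of subscript $K$ lie in $\Omega$.

If $k\geq2$, then $l=1$, and we write $w=w_1$. Inverting the second relation if necessary, write it as $(e'_0)^{\pm1}=Ue_w^\epsilon U'$. Then $e_w^\epsilon$ equals the reduced word $Q=U^{-1}(e'_0)^{\pm1}U'^{-1}$ in the letters $e'_i$. Eliminating the $e_i$ leaves the relation $Q^\epsilon=e'_wQ_x$, where $Q_x$ is the shift of $Q$ by $x$.

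If $w<K$, all the letters of subscript $K$ lie in $Q_x$. If $w=K$, they lie in $e'_wQ_x$. This word is reduced: as $w>x$, a cancellation would mean that $U$ ends with $e'_{w-x}$, which Step 2 excludes.
\end{proof}

The relations also locate the periodic directions. Send the initial end of each generator to the end with which its right side begins, and the terminal end to the end with which its right side finishes. Give each such step the subscript of that letter as its weight. We call this the \emph{end map}.

By legality, a step of weight $c$ from $d$ to $d'$ means that $Df^m(d)=Df^{m-c}(d')$ for large $m$, allowing for the shift in the subscripts of $e'$. Every periodic direction is an iterate of an end of a generator. We obtain the following.

\begin{lem}\label{lem:ends}
The number of periodic directions at an orbit of periodic vertices is at most the total weight of the cycles of the end map at that orbit. Equality holds if no replacement was made in Step 2, and in particular in case (B) with $l=2$.
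\end{lem}

For the equality, note that before any replacement the end map is just the first return map of $Df$ to the ends of the generators.

\section{The minimal stretch factor}

We can now complete the proof.

\begin{thm}\label{thm:main}
For every $n\geq2$, the least stretch factor of a fully irreducible element of $\Out(F_n)$ is $\theta_n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $n=2$ is classical, since $\Out(F_2)=\mathrm{GL}_2(\Z)$. By Proposition \ref{prop:upper}, it is enough to derive a contradiction from the assumption $\lambda<\theta_n$ of Section \ref{sec:structure}. Besides \eqref{eq:basic} and \eqref{eq:pair}, we use the following consequences of the values of $\theta_n$:
\begin{gather*}
t>0.831 \ \text{ and hence }\ t^3+t^4>1;\\
\lambda<1.124\ \text{ if } n\geq5;\qquad \lambda<1.11\ \text{ if } n\geq6;\\
\lambda^{3r}<4\ \text{ if } n=3;\qquad \lambda^{3r}<5.3\ \text{ if } n\leq6 .
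\end{gather*}

We first dispose of the trinomials which give the two infinite families with exponent $n+2$.

\begin{lem}\label{lem:trinomial}
Let $a=n+2$ and $1\leq b\leq a$, with $3\mid a+b$. Then $1-X^a-X^b$ cannot both divide $\det(I-XA)$ and vanish at $t$.
\end{lem}

\begin{proof}
Suppose that it does. Since $A$ is primitive, $a$ and $b$ are coprime. In particular $3\nmid a$. If $3\mid n$, then $b\leq n+1$ gives $\lambda\geq\theta_n$. Otherwise $n\equiv2$ and $a-b\equiv2$ modulo $3$. If $a-b=2$, then $n$ is odd and $\lambda=\theta_n$. If $a-b\geq5$, then $a+b\leq2r+1$, contrary to \eqref{eq:pair}.
\end{proof}

In the next two lemmas we have $\sum_jt^{c_j}=1$, and exactly one $c_j$ equals $K=r+V$.

\begin{lem}\label{lem:polygon}
Case (A) of polygon type does not occur.
\end{lem}

\begin{proof}
Here $V=z$. If $N=2$, the relator has three letters, so $z$ is $1$ or $3$. When $z=1$ we contradict \eqref{eq:basic}. When $z=3$, the subscripts $0,c_1,c_2$ are distinct modulo $3$, and we contradict Lemma \ref{lem:trinomial}. So $N\geq3$.

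Suppose first that some $c_j$ is at most $r$. Then
$$1\geq t^r+t^{K-1}(1+t)>t^r+t^{z-1},$$
so $z\geq r+3$ by \eqref{eq:pair}. Since $z\leq2r$, we get $z\geq6$. Also $N\leq4$, because $t^r+4t^{3r}>1$. The relator thus has fewer than $z$ letters, so its winding number is zero. Hence $N=3$, and each residue class contains an even number of letters. Since $K<2z$, the three subscripts $c_j$ must be $r$, $z$ and $K$. Lemmas \ref{lem:gates} and \ref{lem:ends} give $3z\leq c_1+c_3\leq z+K<3z$, a contradiction.

So all the $c_j$ lie in $(r,r+z]$. Adjacent letters of opposite signs have congruent but unequal subscripts. Hence all the $\epsilon_j$ agree, and the right side of \eqref{eq:rel} is a monotone walk on the $z$-gon from $0$ to $s$. Put
$$S=\sum_j t^{c_j-r}=t^{-r}<1+t .$$
If $N\geq z$, every integer in $(r,r+z]$ is among the $c_j$. Then $S\geq t+t^2+t^3>1+t$.

Therefore $N=z-1$, and the $c_j$ are the integers in $(r,r+z]$ which are not divisible by $z$. If $z\geq5$, then $S\geq(1+t)(t^2+t^4)>1+t$. If $z=4$ and $4\nmid n$, then $S\geq t+t^3+t^4>1+t$. Finally let $z=4$ and $4\mid n$, so that $S=t^2+t^3+t^4$. For $n\geq8$ this exceeds $2$. For $n=4$ the subscripts are $5,6,7$, and $\lambda=\theta_4$.
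\end{proof}

\begin{lem}\label{lem:bipartite}
Case (A) of bipartite type does not occur.
\end{lem}

\begin{proof}
Let $z_1\leq z_2$, and orient $e$ so that it starts in $\Z/z_2$. Then $N$ is odd, and the relation is
$$e_0=e_{c_1}\bar e_{c_2}e_{c_3}\cdots e_{c_N}.$$
The consecutive differences in the sequence $0,c_1,\dots,c_N,0$ are nonzero multiples of $z_2$ and of $z_1$ alternately. Write $c_1=jz_2$. By Lemmas \ref{lem:gates} and \ref{lem:ends} we have $j\geq2$ and $c_N\geq2z_1$.

Suppose that $N\geq5$. Each of the pairs $\{c_2,c_3\}$ and $\{c_4,c_5\}$ has a member which is at most $K-z_2\leq r+V/2$. So
$$1\geq2t^{r+V/2}+(N-2)t^{r+V}.$$
This rules out $N=7$. It also gives $V>1.7r$, because $2\cdot2^{-1.85}+3\cdot2^{-2.7}>1$. Now $z_2+V>2r$, so $j\geq3$. As $4z_2>3r\geq K$, we have $j=3$.

All the $c_i$ exceed $r$, since $t^r+4t^{3r}>1$. So any two of them differ by less than $V\leq2z_2$, and the two pairs above have difference exactly $z_2$. Reducing $c_5$ modulo $z_1$ shows that $z_1$ divides one of the numbers $3\pm1\pm1$, so $z_1\leq5$. But $3z_2\leq K<(1+1/1.7)V$ gives $z_2<1.13z_1$. Hence $z_1=z_2=1$ and $r=1$, a contradiction.

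So $N=3$. Write $c_3=c_2+bz_2$, where $b\neq0$. Reducing modulo $z_1$ gives
$$z_1\mid j+b .$$
If $j+b=0$, then $K=c_2=c_1+c_3\geq2V$. This gives $c_1+c_3\leq2r$, contrary to \eqref{eq:pair}. So $j+b\neq0$.

Let $h=\max(c_2,c_3)$. One of $c_1$ and $h$ equals $K$, and the other is smaller. So $t^{c_1}+t^h\geq t^{K-1}(1+t)>t^{V-1}$. The third subscript is $h-|b|z_2$, and \eqref{eq:pair} gives
$$(V-1)+h-|b|z_2\geq2r+2 .$$
Substituting $r=K-V$ and $2K-h-c_1=|h-c_1|$, we obtain
\begin{equation}\label{eq:lattice}
(j+|b|-3)z_2+|h-c_1|\leq3z_1-3 .
\end{equation}
The left side is positive, so $2\leq z_1<z_2$. Therefore $j+|b|\leq5$. If $j+|b|=5$, then \eqref{eq:lattice} gives $z_1\geq6$, which is incompatible with $z_1\mid j+b$.

If $j+|b|=3$, then $(j,b)=(2,1)$ and $z_1=3$. In this case
$$\det(I-XA)=(1+X^{z_2})(1-X^{z_2}-X^{c_2}).$$
The second factor has degree $K-z_2=n+2$, and $z_2+c_2=c_3$ is divisible by $3$. This contradicts Lemma \ref{lem:trinomial}.

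If $j+|b|=4$, then \eqref{eq:lattice} gives $z_1\geq3$. So $z_1=4$, and $(j,b)$ is $(2,2)$ or $(3,1)$. Now \eqref{eq:lattice} reads $z_2+|c_3-c_1|\leq9$, and $4$ divides $c_3$. The complete list of solutions with $c_2>0$ is as follows.
$$
\begin{array}{c|ccccc}
z_2&5&7&7&5&5\\ \hline
(c_1,c_2,c_3)&(10,2,12)&(14,2,16)&(21,13,20)&(15,7,12)&(15,11,16)\\
r&3&5&10&6&7
\end{array}
$$
The first two violate $V\leq2r$. In the third, $t^{20}+t^{21}>t^{10}$ by \eqref{eq:basic}, while $t^{11}+t^{13}>1$ because $\lambda<\theta_{11}$. So $\sum_i t^{c_i}>1$. The last two give $\lambda=\theta_7$ and $\lambda=\theta_8$.
\end{proof}

We turn to case (B). Since $x+y_j\leq K$ and $w_i\leq K$, the equation $\det(I-tA)=0$ gives
$$l\,t^K\leq(1-t^x)(1-kt^{K-x})\leq\bigl(1-\sqrt{kt^K}\bigr)^2 ,$$
and $kt^K<1$. Hence
\begin{equation}\label{eq:growth}
\lambda^K\geq(\sqrt k+\sqrt l\,)^2 .
\end{equation}
The right side is $4$ when $k=l=1$, and it exceeds $5.8$ otherwise.

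\begin{lem}\label{lem:odd}
Case (B) with $l$ odd does not occur.
\end{lem}

\begin{proof}
The relator has odd length $2k+2+l\leq9$. So the presentation has polygon type, and $z$ is odd and at most this length. If $n\geq5$, then $\lambda^K<2\cdot1.124^z$. This is less than $4$ for $z\leq5$ and less than $5.8$ for $z\leq9$, contrary to \eqref{eq:growth}.

For $n\leq4$, inequality \eqref{eq:growth} leaves only $n=4$, $k=l=1$, $z=5$ and $K=8$. The numbers $0,x,y_1,x+y_1,w_1$ are then distinct modulo $5$, and their maximum is $8$. This forces $\min(x,y_1)\leq2$. Therefore $t^8\leq(1-t^2)(1-t^6)$, which fails for $t>0.831$.
\end{proof}

\begin{lem}\label{lem:even}
Case (B) with $(k,l)=(1,2)$ does not occur.
\end{lem}

\begin{proof}
By \eqref{eq:growth} we have $n\geq7$, that is, $r\geq6$. By \eqref{eq:basic} we have $\lambda^{r+1/2}<\lambda^{1/2}+\lambda^{-1/2}<2.003$. Since $2.003^{5/2}<5.8$, it follows that $K>\frac52(r+\frac12)$. So
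\begin{equation}\label{eq:V}
2V\geq3r+3 .
\end{equation}
Write $y=y_1$. We have
\begin{equation}\label{eq:two}
(1-t^x)(1-t^y)=t^{w_1}+t^{w_2}.
\end{equation}
Each term on the right exceeds $1/8$, and the left side is less than $(1-2^{-3/2})^2<0.42$. Using $x+y\leq3r$ and $t^r>1/2$, we deduce that
\begin{equation}\label{eq:sizes}
x+y>2r,\qquad x,y>r/2,\qquad w_1,w_2>r+1,\qquad w_1+w_2>4r .
\end{equation}
Equation \eqref{eq:two} also gives $1\geq t^x+t^{K-x}+t^{\min(w_1,w_2)}$, and the same holds with $y$ in place of $x$. Since $t^r+t^V>3/4$, convexity shows that
\begin{equation}\label{eq:long}
\text{if $x$ or $y$ lies outside $(r,V)$, then } w_1,w_2>2r .
\end{equation}

\smallskip
\emph{Polygon type.} Here $z=V>6$, so the winding number is zero. As $K<2z$ and $K$ occurs once, both $r$ and $z$ occur as subscripts. By \eqref{eq:sizes}, $r$ is $x$ or $y$. Then $w_1$, $w_2$ and $x+y$ all exceed $2r\geq z$. So $\{x,y\}=\{r,z\}$ and $x+y=K$.

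The two remaining letters make up a residue class. Hence $w_1=w_2$, and these letters have opposite signs. They cannot be adjacent in $\Omega$, so they are its first and last letters. The cycles of the end map then have total weight at most $x+w_1<z+K<3z$. This contradicts Lemma \ref{lem:gates}.

\smallskip
\emph{Bipartite type.} Let $e_i$ run from $\Z/z_1$ to $\Z/z_2$. The first relation shows that $\epsilon=1$, that $z_2\mid x$, and that $e'_i$ runs from $i$ to $i+x$ in $\Z/z_1$. Lemmas \ref{lem:gates} and \ref{lem:ends} give $x\geq2z_2$. After relabelling, $\Omega$ contains the subword $e_{w_1}\bar e_{w_2}$. So $w_1-w_2$ is a nonzero multiple of $z_2$.

If $z_2\geq z_1$, then $x\geq V$ and $\min(w_1,w_2)\leq r+z_1\leq2r$, contrary to \eqref{eq:long}. So $z_1>z_2$. Then $z_1+V>2r$, and the first orbit carries exactly $3z_1$ periodic directions. From \eqref{eq:V} we get $K<10z_1/3$. We also get
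\begin{equation}\label{eq:seven}
K\geq3z_1\quad\Longrightarrow\quad z_2\geq7 ,
\end{equation}
because $K\geq3z_1$ means that $r\geq2z_1-z_2$, and then $5z_2\geq4z_1+3\geq4z_2+7$.

If $e'_y$ appears in $\Omega$ with positive sign, comparing endpoints gives $w_1\equiv w_2\pmod{z_1}$. Then $|w_1-w_2|\geq z_1z_2\geq V-1$, so $\min(w_1,w_2)\leq r+1$. This contradicts \eqref{eq:sizes}. Two words remain.

Suppose that $\Omega=e_{w_1}\bar e_{w_2}\bar e'_y$. The end map has a single cycle at the first orbit, of weight $w_1$. So $w_1=3z_1$. Comparing endpoints gives $y=x+cz_1$ and $w_2=x+y+bz_1$ for some integers $b,c$. By \eqref{eq:sizes}, both $|y-x|$ and $|w_2-x-y|$ are less than $V<2z_1$. So $|b|,|c|\leq1$. Now $z_2$ divides $w_1-w_2=(3-b-c)z_1-2x$, so $z_2\leq5$. This contradicts \eqref{eq:seven}.

Suppose that $\Omega=\bar e'_ye_{w_1}\bar e_{w_2}$. Now the end map gives $y+w_2=3z_1$. Comparing endpoints gives $x+y=mz_1$ and $w_1=y+az_1$ for some integers $m,a$. Since $x+y>2r>z_1$ and $K<10z_1/3$, we have $m\in\{2,3\}$. Since $w_1-w_2=(2m+a-3)z_1-2x$, we have
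$$z_2\mid 2m+a-3 .$$
If $m=3$, then $0<w_1<10z_1/3$ gives $-2\leq a\leq3$. So $z_2\leq6$, again contradicting \eqref{eq:seven}.

So $m=2$. Then $z_1>r$ and $K<3z_1$, so $-1\leq a\leq2$.
\begin{itemize}
\item If $a=-1$, then $w_1+w_2=2z_1<4r$, contrary to \eqref{eq:sizes}.
\item If $a$ is $0$ or $1$, then $z_2\leq2$. Now $2z_1\leq K$ gives $V\leq r+4$, contrary to \eqref{eq:V}.
\item If $a=2$, then $z_2\leq3$. Now $y\leq K-2z_1=r+z_2-z_1\leq2$, contrary to \eqref{eq:sizes}. \qedhere
\end{itemize}
\end{proof}

Lemmas \ref{lem:polygon}--\ref{lem:even} exclude every case of Proposition \ref{prop:structure}. So no fully irreducible element of $\Out(F_n)$ has stretch factor less than $\theta_n$.
\end{proof}

\section{Applications}

We record two consequences of Theorem \ref{thm:main}.

\begin{thm}\label{thm:surface}
We have $\delta_{g,1}\geq\theta_{2g}$. In particular, $\liminf_{g\to\infty}\delta_{g,1}^{\,g}\geq\sqrt2$.
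\end{thm}

\begin{proof}
A pseudo-Anosov map of the once-punctured surface of genus $g$ induces a fully irreducible element of $\Out(F_{2g})$ with the same stretch factor \cite{BH}. Now apply Theorem \ref{thm:main}, and note that $\theta_{2g}^{2g}\to2$.
\end{proof}

The second consequence concerns Culler--Vogtmann Outer space with the Lipschitz metric.

\begin{thm}
The least translation length of a fully irreducible element acting on the Outer space of rank $n$ is $\log\theta_n$.
\end{thm}

\begin{proof}
The translation length of such an element $\varphi$ is $\log\lambda(\varphi)$, by \cite{Bestvina}.
\end{proof}

\end{document}
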